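# R-equivalence on homogeneous spaces over number fields and p-adic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a homogeneous space of a connected linear algebraic group, with connected stabilizers. We prove that $X(k)/R$ is finite when $k$ is a number field. When $k$ is $p$-adic, we compute $X(k)/R$ exactly and show that R-equivalence equals Brauer equivalence on smooth compactifications of $X$. The same results hold for commutative stabilizers in simply connected groups.

## 1. Introduction

Two rational points of a $k$-variety $X$ are *R-equivalent* if they are joined by a chain of $k$-morphisms from open subsets of $\mathbb P^1_k$ to $X$.

Call $X$ *admissible* if it is a homogeneous space of a connected linear $k$-group $G$ and one of the following holds:

* the geometric stabilizers are connected;
* the geometric stabilizers are commutative and $G^{\rm ss}$ is simply connected.

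An admissible $X$ with a rational point can be written as $G/H$, with $G$ quasi-trivial and $H$ connected or commutative (§2). Let $M$ be the largest quotient of $H$ of multiplicative type. Choose an exact sequence
$$1\to M\to F\to P\to 1 \tag{1}$$
with $F$ a flasque torus and $P$ a quasi-trivial torus. Evaluating the $F$-torsor $W=(G\times F)/H\to X$ gives a map
$$\theta:X(k)/R\to H^1(k,F).$$

### Previous results

* Over number fields, $X(k)/R$ is finite for tori (Colliot-Thélène–Sansuc [CTS77]) and for connected linear groups (Gille [G]). The torus case also covers $\mathrm{SL}_n/H$ with $H$ commutative.
* For connected linear groups over $p$-adic and totally imaginary number fields, $\theta$ is bijective (Gille, Borovoi–Kunyavskiĭ, Colliot-Thélène; see [BK] and [CT, §8]).
* Over local fields, Kollár [K] proved finiteness for all smooth proper rationally connected varieties. His theorem does not compute the set of classes.
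* For connected $H$, Colliot-Thélène and Kunyavskiĭ [CTK, §6] proved that $\theta$ is surjective over "good" fields of cohomological dimension 2, such as $p$-adic fields. Pirani [Pi] refined this. These results are lower bounds for $X(k)/R$.

Wittenberg's survey [W, §3] records the open problem over number fields: finiteness of $X(k)/R$ for homogeneous spaces with nontrivial stabilizer "remains a challenge, even when $H_{\bar x}$ is connected."

### New results

Let $X^c$ denote any smooth compactification of $X$.

**Theorem A.** *Let $X$ be an admissible variety over a number field $k$. Then $X(k)/R$ and $X^c(k)/R$ are finite.*

**Theorem B.** *Let $X=G/H$ be as above. Suppose that $k$ is $p$-adic, or that $k$ is a totally imaginary number field and $H$ is commutative. Then $\theta$ induces bijections*
$$X(k)/R\;\xrightarrow{\sim}\;X^c(k)/R\;\xrightarrow{\sim}\;H^1(k,F).$$
*In the $p$-adic case, R-equivalence and Brauer equivalence coincide on $X^c(k)$.*

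Theorem A allows real places. Theorem B has no restriction on $p$ or on ramification. We do not determine $X(k)/R$ exactly over number fields in general, and we do not treat noncommutative finite stabilizers.

### Method

We start from the device Zhang [Z] uses for weak approximation, which goes back to Borovoi [B96] and Izquierdo–Lucchini Arteche [ILA]. One replaces $X$ by a torsor $(G\times T)/H$ under an auxiliary torus $T$. This torsor fibres over a torus, and its fibres are controlled by $H^2$ of a finite central group.

We take the auxiliary torus to be flasque. The base is then the quasi-trivial torus $P$, in which any two points lie on a line. The problem becomes that of lifting such lines. This takes place over $k(s)$, where the vanishing theorems used in [Z] fail.

We show that the obstructions disappear after a substitution $s=ct^m$, which fixes the endpoints $0$ and $\infty$ (Theorem 3.4 and Proposition 5.1). Over number fields we apply the device to a maximal torus of $H$ that depends on the given points, and we bound the resulting obstruction independently of that torus.

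The use of torsors on the affine line together with Bruhat–Tits theory is inspired by [G]. The use of locally anisotropic tori is due to Kneser and Harder. Section 5 follows Saltman's approach to Brauer classes through regular models.

## 2. Conventions and quoted results

All ground fields have characteristic zero. A connected linear group $G$ is *quasi-trivial* if $G^{\rm ss}$ is simply connected and $G^{\rm tor}$ is a quasi-trivial torus. A Levi decomposition then embeds $G^{\rm ss}$ in $G$, and $H^1(K,G^{\rm ss})\to H^1(K,G)$ is onto for every field $K\supset k$.

For admissible $X$ we may take $G$ quasi-trivial. For connected stabilizers this is [CTK, Lemme 1.5]. In the commutative case, choose a quasi-trivial torus $Q$ surjecting onto $G^{\rm tor}$ and replace $G$ by $G\times_{G^{\rm tor}}Q$. The stabilizers remain commutative.

For $X=G/H$ and $x\in X(k)$, let $\delta(x)\in H^1(k,H)$ be the class of the fibre of $G\to X$ at $x$. The nonempty fibres of $\delta$ are the $G(k)$-orbits.

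We use class field theory, local and global duality for tori, basic Bruhat–Tits theory [BT], and the following results.

**(Q1) Flasque tori** [CTS77, CTS87]. Every group $M$ of multiplicative type has a resolution (1) split by the splitting field of $M$. Let $F$ be a flasque torus.

* $H^1(k,F)=0$ if $F$ is split by a cyclic extension.
* $H^1(k,F)$ is finite if $k$ is a number field.
* An $F$-torsor on a dense open subset of a smooth variety extends to the whole variety.
* An $F$-torsor on an open subset of $\mathbb A^1_k$ is constant.

In particular, $\theta$ is well defined and factors through $X^c(k)/R$.

**(Q2) Quasi-trivial groups.** Let $G$ be quasi-trivial. Over a number field, $G(k)/R$ is finite [G]. Over a $p$-adic field or a totally imaginary number field, $H^1(k,G)=1$ [PR, Ch. 6] and $G(k)/R=1$ [CT, §8].

**(Q3) The affine line** [RR]. Let $G$ be connected and linear. A $G$-torsor on $\mathbb A^1_k$ with a trivial fibre at some rational point is trivial. The reductive case implies the general one, since torsors under unipotent $k$-groups are trivial on affine schemes.

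**(Q4) Abelianization** [B98]. Let $H$ be connected reductive, with centre $Z_H$ and $M=H^{\rm tor}$. Let $H^{\rm sc}$ be the simply connected cover of its derived group. Let $Z$ be the centre of $H^{\rm sc}$, and let $\mu=\ker(H^{\rm sc}\to H)$. For a maximal torus $T\subset H$, write $T^{\rm sc}$ for its preimage in $H^{\rm sc}$.

The group $A(K)=\mathbb H^1(K,Z\to Z_H)$ fits into exact sequences
$$H^1(K,T^{\rm sc})\to H^1(K,T)\to A(K)\to H^2(K,T^{\rm sc}),\tag{2}$$
$$H^1(K,Z_H)\to A(K)\to H^2(K,Z)\to H^2(K,Z_H),\tag{3}$$
$$H^2(K,\mu)\to A(K)\to H^1(K,M)\to H^3(K,\mu).\tag{4}$$
There is a map $\mathrm{ab}:H^1(K,H)\to A(K)$, functorial in $K$ and $H$ and equivariant under $H^1(K,Z_H)$. It is the identity for tori and the usual connecting map for adjoint groups.

Over a $p$-adic field, $\mathrm{ab}$ is bijective. Over a number field, a class in $H^1(k,H)$ is determined by its image under $\mathrm{ab}$ together with its real localizations.

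**(Q5) Maximal tori.** Suppose a connected reductive group over a $p$-adic field splits over an unramified extension. Then it has a maximal torus $T$ which splits over an unramified extension and has $T^{\rm sc}$ anisotropic [D, §2.4]. Over a number field, a maximal torus can be prescribed up to local conjugacy at finitely many places [PR, §7.1].

**(Q6) Curves over $p$-adic fields.** A Brauer class of the function field of a curve over a $p$-adic field is zero if its value is zero at almost all closed points.

For unramified classes on the smooth projective curve, this follows from Lichtenbaum's duality theorem [L] and continuity of evaluation. Suppose instead that the class has a nonzero residue $\psi$ at a point $q$ with local parameter $\varpi$. Its values at nearby $k(q)$-points $q'$ are a constant plus $(\psi,\varpi(q'))$. By local class field theory, infinitely many of these values are nonzero.

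## 3. Lifting paths of torsors

In this section $k$ is a number field or a $p$-adic field.

**Definition.** Let $H$ be a linear $k$-group. A *path* from $\xi$ to $\xi'$ in $H^1(k,H)$ is an $H$-torsor over an open set $U\subset\mathbb P^1_k$ such that:

* $U$ contains $0$ and $\infty$, and the fibres there have classes $\xi$ and $\xi'$;
* $U(k_v)$ contains the interval $[0,\infty]$ for every real place $v$.

Write $\approx$ for the equivalence relation generated by paths.

Paths are preserved by homomorphisms of groups and by twisting by an $H$-torsor over $k$. A connected $H$ has the same $H^1$ as a Levi subgroup, and a commutative $H$ is a product $M\times\mathbb G_a^d$. So, to construct paths in these two cases, we may assume that $H$ is reductive or that $H=M$, respectively.

**Lemma 3.1.** *Let $M$ be of multiplicative type, with a resolution (1). Suppose $a,a'\in H^1(k,M)$ have the same image in $H^1(k,F)$ and the same real localizations. Then there is a path from $a$ to $a'$.*

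*Proof.* By translation, assume $a=0$. Then $a'=\partial u$ for some $u\in P(k)$, and $u$ lifts to $F(k_v)$ at every real place $v$. By real approximation for the torus $F$, we may modify $u$ by an element of $F(k)$ so that it is arbitrarily close to $1$ at all real places.

Write $P=R_{\Lambda/k}\mathbb G_m$ with $\Lambda$ an étale algebra, and put
$$u(s)=\frac{1+su}{1+s}.\tag{5}$$
This rational map to $P$ has $u(0)=1$ and $u(\infty)=u$. It is defined on $[0,\infty]$ at each real place. Pulling back the $M$-torsor $F\to P$ gives the path. ∎

**Lemma 3.2.** *Let $G$ be semisimple and simply connected over a field $\kappa$ of characteristic zero. Let $\eta\in H^1(\kappa((z)),G)$. There is a connected reductive $\kappa$-group $D$ such that $\eta$ becomes trivial over $L((z))$ for every finite extension $L/\kappa$ over which $D$ is quasi-split.*

*Proof.* Let $\widetilde K$ be the maximal unramified extension of $\kappa((z))$, with valuation ring $\widetilde O$. By Steinberg's theorem, $H^1(\widetilde K,G)=1$. So $\eta$ is represented by a cocycle $(a_\sigma)$ of $\mathrm{Gal}(\bar\kappa/\kappa)$ with values in $G(\widetilde K)$.

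The building of $G_{\widetilde K}$ carries the usual Galois action and the twisted action $\sigma\mapsto a_\sigma\sigma$. By the fixed point theorem, some facet is stable under the twisted action. It defines a parahoric group scheme of the twisted group over $\kappa[[z]]$. Let $D'$ be the reductive quotient of its special fibre. The Borel subgroups of $D'_{\bar\kappa}$ correspond, equivariantly for the twisted action, to the chambers whose closure contains the facet.

Put $D=G\times D'$, and suppose $D_L$ is quasi-split. Then some chamber $\mathcal C'$ is stable under the twisted action of $\mathrm{Gal}(\bar\kappa/L)$. A Borel subgroup $B\subset G_L$ gives a chamber $\mathcal C$ stable under the usual action. Since $G$ is simply connected, the stabilizer $I$ of $\mathcal C$ is the preimage of $B(\bar\kappa)$ in $G(\widetilde O)$.

Write $\mathcal C'=g\mathcal C$ with $g\in G(\widetilde K)$. The cocycle $g^{-1}a_\sigma\sigma(g)$ of $\mathrm{Gal}(\bar\kappa/L)$ takes values in $I$. Hence $\eta_{L((z))}$ extends to a $G$-torsor over $L[[z]]$ whose special fibre comes from $H^1(L,B)$. This set is trivial, because a maximal torus of $B$ is quasi-trivial. By Hensel's lemma the torsor is trivial. ∎

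**Lemma 3.3.** *Let $D$ be connected reductive over a number field $\kappa$. There are an integer $N\ge1$ and a finite set $\Sigma$ of finite places with the following property. If $L/\kappa$ is finite and totally imaginary, and all its local degrees above $\Sigma$ are divisible by $N$, then $D_L$ is quasi-split.*

*The same holds over a $p$-adic field, with $\Sigma$ its single place and with no archimedean condition.*

*Proof.* Write $D^{\rm ad}$ as the twist of a quasi-split adjoint group $D^*$ by $\zeta\in H^1(\kappa,D^*)$. Let $\nu$ be the centre of the simply connected cover of $D^*$. By (Q2), for the fields $L$ in question, $\zeta_L$ is trivial as soon as its image in $H^2(L,\nu)$ is zero.

Let $T$ be a maximal torus of a Borel subgroup of $D^*$. Both $T$ and $T^{\rm sc}$ are quasi-trivial; write $T^{\rm sc}=R_{\Lambda/\kappa}\mathbb G_m$. Then
$$H^2(L,\nu)\hookrightarrow H^2(L,T^{\rm sc})=\mathrm{Br}(L\otimes_\kappa\Lambda).$$
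So it suffices to split one fixed class $\beta\in\mathrm{Br}(\Lambda)$. Let $\Sigma$ contain the finite places above which $\beta$ has a nonzero invariant, and take $N=\mathrm{ord}(\beta)\cdot[\Lambda:\kappa]!$. Then all local invariants of $\beta$ vanish over $L\otimes\Lambda$. ∎

**Theorem 3.4.** *Let $G$ be quasi-trivial, let $H\subset G$ be any closed subgroup, and let $X=G/H$. If $x,x'\in X(k)$ satisfy $\delta(x)\approx\delta(x')$, then $x'$ is R-equivalent to $gx$ for some $g\in G(k)$. Consequently*
$$|X(k)/R|\le |G(k)/R|\cdot|H^1(k,H)/{\approx}|.\tag{6}$$

*Proof.* Let $\mathcal E\to U$ be a path from $\delta(x)$ to a class $\xi$. It suffices to find $x''$ which is R-equivalent to $x$ and has $\delta(x'')=\xi$. Indeed, we can then proceed along a chain of paths and use that the fibres of $\delta$ are $G(k)$-orbits.

Let $\mathcal E_G$ be the induced $G$-torsor. Let $q$ be a closed point outside $U$, with coordinate $s_q\in k(q)^*$. Over the completion $k(q)((z))$, the class of $\mathcal E_G$ comes from $G^{\rm ss}$. Lemmas 3.2 and 3.3 give an integer $N_q$ and a finite set $\Sigma_q$ of places of $k(q)$. We regard these places as $\mathbb Z$-valued valuations.

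Choose a positive integer $c$ with $w(s_q/c)\ne0$ for all $q$ and all $w\in\Sigma_q$. Choose an even $m>0$ divisible by all the integers $N_q\,w(s_q/c)$. Put $\phi(t)=ct^m$.

Let $q'$ lie above $q$ under $\phi$. Its residue field $L$ contains an element $t'$ with $t'^m=s_q/c$. If $w'$ is a place of $L$ above $w\in\Sigma_q$, then
$$e(w'/w)\,w(s_q/c)=m\,w'(t').$$
Hence $N_q$ divides $e(w'/w)$. Also, $L$ has no real place: at such a place $s_q=ct'^m$ would be positive, contrary to the definition of a path.

Therefore $\phi^*\mathcal E_G$ is trivial over the completion at every point outside $\phi^{-1}(U)$. Gluing in trivial torsors extends it to $\mathbb P^1_k$. By (Q3), it is trivial on $\mathbb P^1\setminus\{1\}\cong\mathbb A^1$, since its fibre at $0$ is trivial.

Over $V=\phi^{-1}(U)\setminus\{1\}$, a trivialization gives an $H$-equivariant map $\phi^*\mathcal E\to G$. This descends to a morphism $f:V\to X$ with $\delta(f(0))=\delta(x)$ and $\delta(f(\infty))=\xi$. Translate $f$ by an element of $G(k)$ so that $f(0)=x$, and take $x''=f(\infty)$.

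Finally, the R-class of $gx$ depends only on $x$ and the R-class of $g$. This gives (6). ∎

## 4. Finiteness over number fields

We first define a constant $C(r)$. The group $\mathrm{GL}_r(\mathbb Z)$ has finitely many conjugacy classes of finite subgroups $\Gamma$. For each one, fix an exact sequence of $\Gamma$-lattices
$$0\to\widehat P\to\widehat F\to\mathbb Z^r\to0$$
with $\widehat P$ a permutation lattice and $\widehat F$ flasque. Let $C(r)$ be the largest of the orders $|H^2(\Gamma,\widehat F)|$.

Every $r$-dimensional torus $T$ over a number field $k$ then has a resolution $1\to T\to F_T\to P_T\to1$, split by the splitting field of $T$, with
$$|\text{Ш}^1(k,F_T)|\le C(r).\tag{7}$$
Indeed, by Tate–Nakayama duality, $\text{Ш}^1(k,F_T)$ is dual to a subgroup of $H^2(\Gamma,\widehat F_T)$.

**Proposition 4.1.** *Let $H$ be connected reductive of absolute rank $r$ over a number field $k$. Let $\Sigma$ consist of the archimedean places and the finite places $v$ such that $H$ does not split over $k_v^{\rm nr}$. Then*
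$$|H^1(k,H)/{\approx}|\le C(r)\prod_{v\in\Sigma}|H^1(k_v,H)|<\infty.$$

*Proof.* Let $\xi_0,\dots,\xi_{C(r)}$ be classes with the same localizations at $\Sigma$. We must show that two of them are equivalent.

Inner twisting does not change $r$. It does not change $\Sigma$ either, by Steinberg's theorem over $k_v^{\rm nr}$. After twisting by $\xi_0$, we may therefore assume that all the $\xi_i$ are trivial at $\Sigma$.

Since $H$ is connected, each $\xi_i$ is trivial at almost all places. Choose a nonempty finite set $\Sigma_1$, disjoint from $\Sigma$, outside which all the $\xi_i$ are locally trivial. By (Q5), choose a maximal torus $T\subset H$ such that, at every $v\in\Sigma_1$, the torus $T$ is unramified and $T^{\rm sc}$ is anisotropic. Let $\Sigma_2$ consist of the archimedean places and the places where $T$ is ramified. Then $\Sigma_1\cap\Sigma_2=\emptyset$.

Let $Y$ be the character lattice of $T^{\rm sc}$, and fix $v_0\in\Sigma_1$. For $K=k$ and $K=k_{v_0}$ we have $H^0(K,Y)=0$, so $H^1(K,Y)=H^0(K,Y\otimes\mathbb Q/\mathbb Z)$. Thus $H^1(k,Y)\to H^1(k_{v_0},Y)$ is injective. Duality gives two consequences:

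* (a) $\text{Ш}^2(k,T^{\rm sc})=0$.
* (b) $H^1(k,T^{\rm sc})\to\prod_{v\in\Sigma_2}H^1(k_v,T^{\rm sc})$ is onto.

For (b), use the exact sequence
$$H^1(k,T^{\rm sc})\to\bigoplus_vH^1(k_v,T^{\rm sc})\to H^1(k,Y)^\vee,$$
in which the summand at $v_0$ already surjects onto the last term.

The image of $\mathrm{ab}(\xi_i)$ in $H^2(k,T^{\rm sc})$ is locally zero everywhere. Outside $\Sigma_1$, this is because $\xi_i$ is locally trivial. At $v\in\Sigma_1$, anisotropy gives $H^2(k_v,T^{\rm sc})=0$. By (a) and (2), $\mathrm{ab}(\xi_i)$ lifts to some $a_i\in H^1(k,T)$.

At each $v\in\Sigma_2$, the localization of $a_i$ comes from $H^1(k_v,T^{\rm sc})$. By (b), we may choose the lift $a_i$ to vanish at all $v\in\Sigma_2$. The image of $a_i$ in $H^1(k,H)$ then has the same abelianization and the same real localizations as $\xi_i$. By (Q4), it equals $\xi_i$.

At a place $v\notin\Sigma_2$, the torus $F_T$ is split by a cyclic extension, so $H^1(k_v,F_T)=0$. Hence the images of all the $a_i$ in $H^1(k,F_T)$ lie in $\text{Ш}^1(k,F_T)$. By (7), two of them coincide, say those of $a_i$ and $a_j$ with $i\ne j$. Lemma 3.1 gives a path from $a_i$ to $a_j$, and this induces a path from $\xi_i$ to $\xi_j$. ∎

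**Proof of Theorem A for $X$.** We may assume $X(k)\neq\emptyset$ and write $X=G/H$ with $G$ quasi-trivial. By (6) and (Q2), it suffices to show that $H^1(k,H)/{\approx}$ is finite. For connected $H$ this is Proposition 4.1. For commutative $H$ it follows from Lemma 3.1, since $H^1(k,F)$ and the groups $H^1(k_v,M)$ at real places are finite. ∎

The assertion for $X^c$ is proved in §7.

## 5. Splitting Brauer classes after a substitution

**Proposition 5.1.** *Let $k$ be $p$-adic and let $k'/k$ have degree at most $2$. Let $B\in\mathrm{Br}(k'(s))$ be killed by $n$ and split by $k'^{\rm nr}(s)$. Let $c$ be a sufficiently large power of $p$, and let $m$ be sufficiently divisible, depending on $c$. Put $s=ct^m$.*

*Then there is a monic separable polynomial $\Phi\in k(t)[Y]$ of degree $n$ such that $k'(t)[Y]/(\Phi)$ splits $B$.*

For the application to unitary groups, it is essential that $\Phi$ has coefficients in $k(t)$.

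*Proof.* Write $B=(\chi,f)$, with $\chi$ an unramified character of $k'$ and $f\in k'(s)^*$. Let $\sigma$ generate $\mathrm{Gal}(k'/k)$. For a $p$-adic field $L$, write $v_L$ for its normalized valuation and $\mathbb F_L$ for its residue field.

**Step 1: a model.** Starting from $\mathbb P^1_{O_{k'}}$, repeatedly blow up $\sigma$-stable finite sets of closed points. This yields a regular projective model $\mathcal X'$, with an action of $\sigma$, on which the following divisor $\Delta$ has strict normal crossings: $\Delta$ is the union of the special fibre and the supports of the divisors of $f$, $\sigma f$ and $s$.

After blowing up all crossing points once more, $\sigma$ does not exchange two components of $\Delta$ that meet. The quotient $\mathcal X=\mathcal X'/\langle\sigma\rangle$ is a normal projective model of $k(s)$.

Let $z'\in\mathcal X'$ be a closed point, with residue field $\kappa(z')$. Near $z'$, write $f=u\prod x_i^{a_i}$. Here $u$ is a unit and the $x_i$ define the one or two components of $\Delta$ through $z'$.

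The residue of $B$ along $x_i=0$ is $a_i\chi$; it is defined because $\chi$ is unramified there. Since $nB=0$, the character $na_i\chi$ vanishes on this regular curve, and hence at $z'$. So we can write
$$a_i\,\chi(\mathrm{Frob}_{\kappa(z')})=b_i/n\quad\text{in }\mathbb Q/\mathbb Z,\qquad b_i\in\mathbb Z.$$
Put $g_{z'}=\prod x_i^{b_i}$.

Let $L/k'$ be finite, and let $q\in\mathbb P^1(L)$ be a point outside $\Delta$ that specializes to $z'$. The formula for the invariant of an unramified cyclic algebra gives
$$\mathrm{inv}_L B(q)=\frac{[\mathbb F_L:\kappa(z')]\;v_L(g_{z'}(q))}{n}\quad\text{in }\mathbb Q/\mathbb Z.\tag{8}$$

**Step 2: two kinds of crossing points.** Let $z'$ be a crossing point of $\Delta$, with image $z\in\mathcal X$. Say that $z$ has *type I* if $\kappa(z')=\kappa(z)$, and *type II* otherwise.

In type II, $\sigma$ fixes $z'$ and acts nontrivially on $\kappa(z')$. It preserves each component through $z'$, so $\varepsilon=\sigma(g_{z'})/g_{z'}$ is a unit at $z'$. By independence of characters, there is $\lambda\in\mathcal O_{\mathcal X',z'}$ such that $\lambda+\sigma(\lambda)\varepsilon$ is a unit. Then
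$$g_z=\lambda g_{z'}+\sigma(\lambda g_{z'})$$
lies in $k(s)^*$ and differs from $g_{z'}$ by a unit at $z'$.

**Step 3: the substitution.** Take $c$ large enough that $\mathrm{ord}_x(s/c)\ne0$ for every vertical component $x$ of $\mathcal X'$. Take $m$ divisible by all the integers $n\cdot\mathrm{ord}_x(s/c)$.

Let $\mathcal Y$ be the normalization of $\mathcal X$ in $k(t)$. The order of $s/c$ along a vertical component of $\mathcal X$ divides its order along a component of $\mathcal X'$ above it. So the equation $t^m=s/c$ shows that every vertical component of $\mathcal Y$ has ramification index over $\mathcal X$ divisible by $n$.

Consider the finitely many points $y\in\mathcal Y$ above points $z$ of type I or II. Let $\mathcal O$ be their semilocal ring, with maximal ideals $\mathfrak m_y$. For each $y$ we define a nonzero ideal $I_y$ and a monic polynomial $\Phi_y$ of degree $n$ modulo $I_y$.

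*Type I.* Put $I_y=\mathfrak m_y$. Let $\Phi_y$ be a monic irreducible polynomial of degree $n$ over the finite field $\kappa(z)$, viewed over $\kappa(y)$.

*Type II.* The orders of $g_z$ along the vertical components of $\mathcal Y$ are divisible by $n$. By weak approximation, there is $h\in k(t)^*$ such that $g_zh^n$ has order zero along all of them. Write $g_zh^n=a/b$, with $a,b\in\mathcal O$ outside every vertical prime of height one. Put
$$g_y=ab^{n-1},\qquad I_y=\mathcal O\cap g_y\mathfrak m_y\mathcal O_{\mathcal Y,y},\qquad \Phi_y=Y^n-g_y.$$
Thus $g_y\in g_z\,k(t)^{*n}$. The zero locus of $I_y$ consists of $y$ and some horizontal curves through $y$. An integral horizontal curve is finite over the henselian ring $O_k$, so it has only one closed point. Hence $\mathfrak m_y$ is the only maximal ideal containing $I_y$.

The ideals $I_y$ are therefore pairwise comaximal. Choose a monic $\Phi\in\mathcal O[Y]$ of degree $n$ with $\Phi\equiv\Phi_y\pmod{I_y}$ for every $y$. Adding a suitable element of the infinite ideal $\bigcap I_y$ to its constant term makes $\Phi$ separable.

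**Step 4: evaluation.** Consider the curves whose function fields are the factors of $k'(t)[Y]/(\Phi)$. By (Q6), it suffices to show that $B$ vanishes at almost all their closed points.

Such a point has a residue field $L\supset k'$ and coordinates $t_0,Y_0\in L$. We discard the finitely many points at which one of the nonzero functions used above has a zero or a pole. Let $q=ct_0^m$ specialize to $z'\in\mathcal X'$, and let $t_0$ specialize to $y\in\mathcal Y$. These two points have the same image $z\in\mathcal X$. There are three cases.

* *The point $z'$ is not a crossing point.* Locally $\Delta$ is one vertical component $x=0$, and $s/c$ is a unit times $x^e$, with $e\ne0$ and $ne\mid m$. Then $e\,v_L(x(q))=m\,v_L(t_0)$. So $n$ divides $v_L(x(q))$, and hence $v_L(g_{z'}(q))$.
* *The point $z$ has type I.* The element $Y_0$ is integral, and its reduction is a root of $\Phi_y$. So $n$ divides $[\mathbb F_L:\kappa(z)]=[\mathbb F_L:\kappa(z')]$.
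* *The point $z$ has type II.* The element $Y_0$ is integral, and the congruence for $\Phi$ gives $Y_0^n\in g_y(t_0)(1+\mathfrak m_L)$. So $n$ divides $v_L(g_y(t_0))$, and hence $v_L(g_{z'}(q))$.

In each case, (8) gives $B(q)=0$. ∎

## 6. The exact formula

**Proposition 6.1.** *Let $H$ be connected reductive over a $p$-adic field $k$. Two classes in $H^1(k,H)$ with the same image in $H^1(k,F)$ are joined by a path.*

*Proof.* By twisting, assume that the two classes are $1$ and $\xi$. Put $\alpha=\mathrm{ab}(\xi)$. We construct a family of abelian classes from $0$ to $\alpha$, and then lift it to a family of torsors after a substitution.

Let $E/k$ be a finite Galois extension splitting $H$ and $P$. Call a finite extension $L/k$ *suitable* if $EL/L$ is unramified. In particular, $E$ is suitable.

**Step 1: $\alpha$ is a sum of corestrictions from suitable fields.**

We first show that $P(k)$ is generated by norms from suitable fields. Consider a factor $R_{k_1/k}\mathbb G_m$ of $P$, where $k_1\subset E$. Let $\varphi\in\mathrm{Gal}(E^{\rm nr}/k_1)$ be a lift of Frobenius. Its fixed field $L$ is finite over $k_1$ and suitable. By local class field theory, the image of $N_{L/k_1}L^*$ in
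$$k_1^*/N_{E/k_1}E^*=\mathrm{Gal}(E/k_1)^{\rm ab}$$
contains the class of $\varphi$. The Frobenius lifts generate $\mathrm{Gal}(E/k_1)$, so these norm groups and $N_{E/k_1}E^*$ generate $k_1^*$. Since $L$ is a factor of $k_1\otimes_kL$, the group $N_{L/k_1}L^*$ lies in $N_{L/k}P(L)$, and the same holds for $E$. This proves the assertion about $P(k)$.

The image of $\alpha$ in $H^1(k,M)$ comes from $P(k)$. It is therefore a sum of corestrictions from suitable fields $L$. Each summand lifts to $A(L)$ by (4), since $H^3(L,\mu)=0$. The remaining difference comes from $H^2(k,\mu)$. This group equals $\mathrm{cor}_{E/k}H^2(E,\mu)$, because $k$ has cohomological dimension $2$. Thus
$$\alpha=\sum_j\mathrm{cor}_{L_j/k}\beta_j,\qquad \beta_j\in A(L_j),\quad L_j\text{ suitable}.$$

**Step 2: a family of abelian classes.**

By (Q5), choose an unramified maximal torus $T_j\subset H_{L_j}$ with $T_j^{\rm sc}$ anisotropic. Then $H^2(L_j,T_j^{\rm sc})=0$, so $\beta_j$ lifts to some $a_j\in H^1(L_j,T_j)$.

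The torus $T_j$ is split by a cyclic extension. So (Q1) and Lemma 3.1 give a path $a_j(s)$ from $0$ to $a_j$, of the form (5). Its fibre class is locally constant in $s$, because the connecting map $\partial$ has open kernel. Map these paths to abelian cohomology and put
$$\alpha(s)=\sum_j\mathrm{cor}_{L_j(s)/k(s)}\,a_j(s)\in A(k(s)).$$
This class is defined on an open subset of $\mathbb P^1_k$. Its value is $0$ at rational points near $0$, and $\alpha$ at rational points near $\infty$.

**Step 3: the obstruction to lifting.**

Let $H^*$ be the quasi-split inner form of $H^{\rm sc}$. Its centre is $Z$. Write $H^{\rm ad}$ as a twist of $H^*/Z$, and let $\tau\in H^2(k,Z)$ be the image of the twisting class. Define
$$\gamma=\tau+(\text{image of }\alpha(s))\in H^2(k(s),Z).$$

Let $K\supset k(s)$ be a field, and suppose that $\gamma_K$ comes from $H^1(K,H^*/Z)$. We claim that $\alpha(s)_K$ lies in the image of $\mathrm{ab}$.

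By twisting, the image of $\alpha(s)_K$ in $H^2(K,Z)$ comes from a class $\bar\eta\in H^1(K,H^{\rm ad})$. By (3), the image of $\bar\eta$ in $H^2(K,Z_H)$ is zero. So $\bar\eta$ lifts to some $\eta\in H^1(K,H)$. Again by (3), the difference $\alpha(s)_K-\mathrm{ab}(\eta)$ comes from $H^1(K,Z_H)$. Modifying $\eta$ by this central class proves the claim.

We also need to know the shape of $\gamma$. For finite $L/k$, put
$$\mathcal N(L)=\ker\big(H^2(L(s),Z)\to H^2(L^{\rm nr}(s),Z)\big).$$
These groups are preserved by corestriction and by Galois conjugation. The Hochschild–Serre spectral sequence gives
$$\mathcal N(L)=H^1\big(\mathrm{Gal}(L^{\rm nr}/L),\,H^1(L^{\rm nr}(s),Z)\big).$$
Since $\widehat{\mathbb Z}$ has cohomological dimension $1$, corestriction $\mathcal N(L')\to\mathcal N(L)$ is onto whenever $L'/L$ is unramified.

By Hilbert 90, $a_j(s)$ dies over $L_j^{\rm nr}(s)$. Its image in $H^2(L_j(s),Z)$ therefore lies in $\mathcal N(L_j)$, and so is a corestriction from $\mathcal N(EL_j)$. Likewise, $\tau$ is the corestriction of a class over $E$, and that class dies over $E^{\rm nr}$. Hence
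$$\gamma\in\mathrm{cor}_{E/k}\,\mathcal N(E).\tag{9}$$

**Step 4: reduction to type A.**

Fix a Borel pair in $H^*$. Let $\Theta$ be the set of simple roots whose fundamental weights do not lie in the root lattice. This set is Galois stable. Let $J$ be the derived group of the corresponding Levi subgroup. Then $J$ is quasi-split, simply connected, and split by $E$.

The intersection of $J$ with the chosen maximal torus is the common kernel of the fundamental weights outside $\Theta$. These weights are trivial on $Z$, so $Z\subset J$.

In Bourbaki's numbering, $\Theta$ is as follows.

| Type | $\Theta$ |
|---|---|
| $A_l$ | all nodes |
| $B_l$ | $l$ |
| $C_l$ | the odd nodes |
| $D_l$ | the odd nodes $\le l-2$, together with $l-1$ and $l$ |
| $E_6$ | $1,3,5,6$ |
| $E_7$ | $2,5,7$ |
| $E_8,F_4,G_2$ | none |

Every connected component of $\Theta$ has type A. Thus $J=\prod_iR_{k_i/k}J_i$, where $J_i$ is either $\mathrm{SL}_{n_i}$ or the quasi-split group $\mathrm{SU}_{n_i}$ of a quadratic extension $k_i'/k_i$. In the first case put $k_i'=k_i$. In both cases $k_i'\subset E$.

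Let $Z_i$ be the centre of $J_i$. By Shapiro's lemma, the image of $\gamma$ in $H^2$ of the centre of $J$ has components $\gamma_i\in H^2(k_i(s),Z_i)$. The component $\gamma_i$ is obtained by restricting $\gamma$ to $k_i(s)$ and applying $Z_{k_i}\to Z_i$.

By (9) and the double coset formula, this restriction of $\gamma$ lies in $\mathrm{cor}_{E/k_i}\mathcal N(E)$. Therefore
$$\gamma_i=\mathrm{cor}_{k_i'/k_i}B_i,\qquad B_i\in H^2(k_i'(s),\mu_{n_i})=\mathrm{Br}(k_i'(s))[n_i],$$
where $B_i$ is split by $k_i'^{\rm nr}(s)$.

**Step 5: killing the obstruction.**

Apply Proposition 5.1 to all the $B_i$, with a common substitution $s=ct^m$. We obtain étale algebras $C_i=k_i(t)[Y]/(\Phi_i)$ of degree $n_i$ such that $C_i'=C_i\otimes_{k_i}k_i'$ splits $B_i$.

Over $k_i(t)$, the group $J_i$ has a maximal torus $S_i$ which becomes the norm one torus of $C_i'$ over $k_i'(t)$. For $\mathrm{SL}_{n_i}$, use the regular representation of $C_i$. For $\mathrm{SU}_{n_i}$, use the nondegenerate hermitian form
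$$(x,y)\longmapsto \mathrm{Tr}_{C_i'/k_i'(t)}\big(x\bar y/\Phi_i'(Y)\big)$$
on $C_i'$, where $\Phi_i'$ is the derivative of $\Phi_i$. By Euler's formula, the elements $1,Y,\dots,Y^{\lfloor n_i/2\rfloor-1}$ span a totally isotropic subspace. So the special unitary group of this form is quasi-split, and is therefore isomorphic to $J_i$ over $k_i(t)$. Take $S_i$ to be its intersection with the group of multiplications by units of $C_i'$.

By Hilbert 90, $H^2(k_i'(t),S_i)$ injects into $\mathrm{Br}(C_i')$. Hence $B_i$ dies in $H^2(k_i'(t),S_i)$. By corestriction, $\gamma_i$ dies in $H^2(k_i(t),S_i)$.

Put $S=\prod_iR_{k_i(t)/k(t)}S_i$, so that $Z\subset S\subset H^*$ over $k(t)$. The class $\gamma$ dies in $H^2(k(t),S)$. It therefore comes from $H^1(k(t),S/Z)$, and hence from $H^1(k(t),H^*/Z)$.

By Step 3, there is $\eta\in H^1(k(t),H)$ with $\mathrm{ab}(\eta)=\alpha(ct^m)$. Spread out $\eta$ and this equality over a dense open set $U\subset\mathbb P^1_k$. Choose $t_0,t_1\in U(k)$ sufficiently close to $0$ and $\infty$, respectively. By Step 2,
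$$\mathrm{ab}(\eta(t_0))=0,\qquad \mathrm{ab}(\eta(t_1))=\alpha.$$
Since $\mathrm{ab}$ is bijective over $k$, these two fibres have classes $1$ and $\xi$. A change of coordinate sending $t_0,t_1$ to $0,\infty$ gives the path. ∎

**Bijectivity of $\theta$ in Theorem B.** Suppose $\theta(x)=\theta(x')$. Then $\delta(x)\approx\delta(x')$, by Lemma 3.1 if $H$ is commutative and by Proposition 6.1 otherwise. Since $G(k)/R=1$, Theorem 3.4 shows that $x$ and $x'$ are R-equivalent.

For surjectivity, each map in
$$X(k)\to H^1(k,H)\to H^1(k,M)\to H^1(k,F)$$
is onto. For the first, use $H^1(k,G)=1$. The second is bijective when $H$ is commutative, and is onto by (Q4) and (4) otherwise. For the third, use $H^1(k,P)=0$. ∎

## 7. Compactifications

We use two results of Florence [F], valid over any field $k$ of characteristic zero.

* For a homogeneous space $X$ of a connected linear group, $X^c(k)\ne\emptyset$ implies $X(k)\neq\emptyset$.
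* For a linear $k$-group $H$, every $H$-torsor over $k((t))$ becomes constant over some $k((t^{1/n}))$.

**Lemma 7.1.** *Let $X$ be a homogeneous space of a connected linear group $G$. Then $X(k)\to X^c(k)/R$ is onto.*

*Proof.* By the first result we may assume $X=G/H$. Any two smooth compactifications are dominated by a third, and birational morphisms of smooth proper varieties induce bijections on R-classes [CTS77, Prop. 10]. By equivariant resolution of singularities, we may therefore assume that the action of $G$ extends to $X^c$.

Let $z\in X^c(k)$. By smoothness, there is $\tilde z\in X^c(k[[t]])$ which reduces to $z$ and whose generic point lies in $X$. After replacing $t$ by a root of $t$, we may assume that $\delta(\tilde z)$ comes from $H^1(k,H)$.

Twist the $H$-torsor $G\to X$ by this constant class. We obtain a left $G$-torsor $V$ over $k$ and an equivariant map $\pi:V\to X$, with $\tilde z=\pi(v)$ for some $v\in V(k((t)))$.

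Use $v$ to glue the constant torsor $V\times\mathbb G_m$ to the trivial torsor over $k[[t]]$. By (Q3), the resulting torsor on $\mathbb A^1$ is trivial. This means that $v=g\cdot u$ for some $g\in G(k[[t]])$ and $u\in V(k[t,t^{-1}])$.

The map $\pi\circ u$ extends to $f:\mathbb P^1\to X^c$, and $z=g(0)f(0)$. Hence $z$ is R-equivalent to $g(0)f(1)\in X(k)$. ∎

**End of the proof of Theorem A.** By Lemma 7.1, $X^c(k)/R$ is a quotient of the finite set $X(k)/R$. ∎

**End of the proof of Theorem B.** The bijection $\theta$ factors as
$$X(k)/R\to X^c(k)/R\to H^1(k,F).$$
The first map is onto by Lemma 7.1, so both maps are bijective.

Now let $k$ be $p$-adic. Extend the $F$-torsor $W$ to $X^c$ by (Q1). Its cup products with the elements of $H^1(k,\widehat F)$ are classes in $\mathrm{Br}(X^c)$. By local duality, these classes separate any two points with different images in $H^1(k,F)$. Thus Brauer equivalent points of $X^c(k)$ are R-equivalent. The converse holds because $\mathrm{Br}(\mathbb P^1_k)=\mathrm{Br}(k)$. ∎
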